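\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{note}[theorem]{Note}
\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\F{\mathbb{F}}\def\E{\mathbb{E}}
\def\cO{\mathcal{O}}\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}
\def\cF{\mathcal{F}}\def\cG{\mathcal{G}}\def\cN{\mathcal{N}}\def\cR{\mathcal{R}}
\def\bL{\mathbf{L}}\def\bB{\mathbf{B}}\def\ee{\mathbf{e}}\def\one{\mathbf{1}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\inv}{inv}\DeclareMathOperator{\ord}{ord}

\title[Ranks of twisted Fermat quotient curves]{Ranks of twisted Fermat quotient curves and of Kummer twists of abelian varieties}
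\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\ell^N$ be a power of an odd prime. We prove that, for almost all integers $\delta$, the $\ell^\infty$-Selmer corank over $\Q$ of the new part of the Jacobian of $y^{\ell^N}=x^r(\delta-x)^s$ is the least value allowed by its root number. The coranks $0$ and $1$ each occur with density $1/2$, and the average corank is $1/2$. We deduce this from a general theorem on $\mu_{\ell^N}$-twists of abelian varieties, which requires no hypothesis on their $\ell$-torsion.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $m=\ell^N>1$ be a power of an odd prime $\ell$, and let $\zeta$ be a primitive $m$-th root of unity. Fix positive integers $r,s,t$ prime to $\ell$ with sum $m$. For an integer $\delta\geq1$, the twisted Fermat curve $X^m+Y^m=\delta$ covers the curve
\[
C_\delta:\ y^m=x^r(\delta-x)^s .
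\]
Let $J_\delta$ be the new part of the Jacobian of $C_\delta$, that is, its quotient by the image of the Jacobian of $y^{m/\ell}=x^r(\delta-x)^s$. It is an abelian variety over $\Q$ of dimension $\varphi(m)/2$ with CM by $\Z[\zeta]$. We write $W(\delta)=\pm1$ for its root number.

The root number should govern the parity of the rank of $J_\delta(\Q)$. The minimalist conjecture predicts much more: for almost all $\delta$, it should determine the rank itself. We prove this for the $\ell^\infty$-Selmer corank. The natural setting for the proof is the following.

\begin{definition}
A nonzero abelian variety $A/\Q$ has \textit{$\zeta$-multiplication} if it is given with a Galois equivariant ring embedding $\Z[\zeta]\to\End(A_{\overline\Q})$. We call it \textit{primitive} if the integers are the only endomorphisms of $A$ that are defined over $\Q$ and commute with $\zeta$. We write $A_\delta$ for the twist of $A$ by the Kummer class of $\delta$ in $H^1(\Q,\mu_m)$, and $\rk(A_\delta)$ for the $\Z_\ell$-corank of its $\ell^\infty$-Selmer group over $\Q$.
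\end{definition}

\begin{note}
The Mordell--Weil rank of $A_\delta(\Q)$ is at most $\rk(A_\delta)$. Equality holds if the $\ell$-part of the Tate--Shafarevich group is finite.
\end{note}

We recall earlier work. Root numbers of Fermat quotients were computed, in increasing generality, by Gross--Rohrlich \cite{GR}, Stoll \cite{Sto}, Shu \cite{Shu1} and Yanagihara \cite{Ya}. Less is known about ranks. Chang \cite{Ch} bounded them by descent for sparse sets of twists. Diaconu--Tian \cite{DT} and Shu \cite{Shu2} studied twists over fields containing $\zeta+\zeta^{-1}$ or $\zeta$. For $\ell=3$, Shnidman--Weiss \cite{SW} obtained bounded average ranks in cyclotomic twist families. For $m=3$, Alp\"oge--Bhargava--Shnidman \cite{ABS} and Koymans--Smith \cite{KS1} proved that a positive proportion of twists have rank zero. Smith \cite{Sm} proved density one theorems for twists of prime order, when the twisting automorphism is defined over the base field and the residual representation satisfies certain hypotheses. The first condition fails for $\mu_m$ over $\Q$. For $\ell\geq5$ we know of no earlier result giving $J_\delta(\Q)$ rank zero for even a positive proportion of $\delta$.

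Our main results are the following.

\begin{theorem}\label{fermat}
Let $\delta$ run over the positive $m$-th power free integers, ordered by size. Outside a set of density zero,
\[
\rk(J_\delta)=\begin{cases}0&(W(\delta)=1)\\ 1&(W(\delta)=-1).\end{cases}
\]
Each case has density $1/2$, and the average of $\rk(J_\delta)$ is $1/2$. In particular, $J_\delta(\Q)$ is finite for almost all $\delta$ with $W(\delta)=1$.
\end{theorem}

\begin{theorem}\label{general}
Let $A/\Q$ be a primitive abelian variety with $\zeta$-multiplication. Then $\rk(A_\delta)\leq1$ for a set of positive integers $\delta$ of density one. More precisely,
\[
\sum_{\substack{\delta\leq X\\ \rk(A_\delta)\geq2}}\rk(A_\delta)=o(X).
\]
\end{theorem}

Both theorems are unconditional. Some hypothesis on endomorphisms is necessary in Theorem \ref{general}, as $A=J_1\times J_1$ shows.

We take from Smith \cite{Sm} the idea of splitting the integers into products of sets of primes, and of expressing an alternating sum of Cassels--Tate pairings over a cube of twists by a Frobenius element. We also use presentations of Galois groups in the style of Koch \cite{Ko} and the Gowers--Cauchy--Schwarz inequality. Our character sum estimate is a relative of the trilinear sieve of \cite{KS1}, and our use of Tamagawa ratios may be compared with \cite{KS2}.

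Two points allow us to dispense with residual hypotheses. First, we compute the alternating sum in the lattice that a pair of Selmer classes spans in the square of the rational Tate module. There it is governed by a Heisenberg extension of $\Q$, which is nontrivial for a simple reason. Second, we bound a fixed deep layer of the Selmer group without determining the distribution of the first layers, which can be large.

The paper is arranged as follows. Section 2 recalls the Selmer groups and their pairing, and Section 3 contains the analytic input. In Section 4 we describe the Selmer groups by finite data called types. Section 5 proves that the Cassels--Tate pairing oscillates among twists of a given type. In Section 6 we deduce the two theorems.

\medskip
\textbf{Notation.}
\begin{itemize}
\item Let $e=\varphi(m)$, $\cO=\Z_\ell[\zeta]$ and $\lambda=\zeta-1$, so that $\lambda^e\cO=\ell\cO$. A bar denotes complex conjugation on $\cO$.
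\item Let $G=\Gal(\overline\Q/\Q)$, and let $G_p\supset I_p$ be decomposition and inertia groups. Cochains are continuous, and $\partial$ is their differential. Since $\ell$ is odd, the real place imposes no local condition.
\item Let $\kappa_\delta(g)=g(\delta^{1/m})/\delta^{1/m}$, using the real root, so that $\kappa_{\delta\delta'}=\kappa_\delta\kappa_{\delta'}$.
\item We write $\ee(x)=\exp(2\pi ix)$, $\E$ for an average, $\one$ for an indicator function, and $\nu(\delta)$ for the number of prime divisors of $\delta$.
\item $X$ is a large integer and $\omega=\log\log X$. Implied constants may depend on $A$, $m$ and auxiliary parameters that are fixed before $X$.
\end{itemize}

\section{Selmer groups of the twists}

We fix $A$ as in Theorem \ref{general}. Let $S_0$ consist of $\ell$ and the primes of bad reduction of $A$.

\subsection{Lattices}
Let $T=T_\ell A$ and $V=T\otimes\Q_\ell$. These are $\cO$-modules on which $G$ acts semilinearly. The rational Tate module $V_\delta$ of $A_\delta$ is $V$ with $g$ acting as $\kappa_\delta(g)g$. A \textit{lattice} in $V$ or $V^2$ always means a $G$-stable $\cO$-lattice. It is stable under every twisted action.

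\begin{lemma}\label{lattice}
There is an integer $c\geq0$ such that the $\Z_\ell$-algebra generated by $\cO$ and $G$ in $\End_{\Z_\ell}(T)$ contains $\ell^c\End_{\Z_\ell}(T)$. Hence a lattice contained in $T$ but not in $\ell T$ contains $\ell^cT$, and $V$ has finitely many lattices up to scaling by powers of $\ell$.
\end{lemma}
\begin{proof}
By Faltings' theorems \cite{Fa}, $V$ is semisimple under $G$, and therefore under $\mu_m\rtimes G$. By the same theorems and primitivity, the commutant of $\mu_m\rtimes G$ is $\Q_\ell$. So this group spans $\End_{\Q_\ell}(V)$.
\end{proof}

For a lattice $\Lambda\subset V$, let $\Sel_\delta(\Lambda)\subset H^1(G,V_\delta/\Lambda)$ be the group of classes that come from $H^1_f(G_p,V_\delta)$ at every prime $p$. Here $H^1(G_p,V_\delta)=0$ for $p\neq\ell$. This is the $\ell^\infty$-Selmer group of an abelian variety isogenous to $A_\delta$ with Tate module $\Lambda$ \cite[Example 3.11]{BK}. Let $\rk_j(\delta)$ be the largest $h$ such that $\Sel_\delta(T)$ contains $(\Z/\ell^j)^h$. It is nonincreasing in $j$, with limit $\rk(A_\delta)$.

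\subsection{The Cassels--Tate pairing}
Summing a polarization over $\mu_m$ and rescaling, we obtain a nondegenerate alternating $G$-equivariant form $\psi:V\times V\to\Q_\ell(1)$ with $\psi(ax,y)=\psi(x,\bar ay)$ for $a\in\cO$ and $\psi(T,T)=\Z_\ell(1)$. It is equivariant on every $V_\delta$. Let $\Lambda^\vee$ denote the dual of a lattice $\Lambda$.

If $\Lambda''\subset\Lambda'^\vee$, we have the Cassels--Tate pairing
\[
\langle\ ,\ \rangle:\Sel_\delta(\Lambda')\times\Sel_\delta(\Lambda'')\to\Q_\ell/\Z_\ell .
\]
It is bilinear, antisymmetric and compatible with change of lattices (\cite{Fl}, \cite[Theorem 1.3]{MS}). We use it in a symmetrized form. Define a symmetric pairing on $V^2$, with values in $\Q_\ell/\Z_\ell(1)=\mu_{\ell^\infty}$, by
\[
B((x,y),(x',y'))=\tfrac12\bigl(\psi(x,y')+\psi(x',y)\bigr).
\]
It vanishes on $L'\times L'$, where $L'=\Lambda'\oplus\Lambda''$. Let $\gamma:G\to V_\delta^2/L'$ be a cocycle representing a pair of Selmer classes $(v,w)$. Choose a cochain $\tilde\gamma:G\to V_\delta^2$ lifting $\gamma$. For each $p$ choose a \textit{local lift}, that is, a cocycle $\gamma_p:G_p\to V_\delta^2$ lifting $\gamma|_{G_p}$ whose class lies in $H^1_f$. Finally, choose a cochain $\varepsilon$ with $\partial\varepsilon=B(\partial\tilde\gamma\cup\tilde\gamma)$. Then
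\begin{equation}\label{CT}
\langle v,w\rangle=\sum_p\inv_p\bigl(B((\tilde\gamma-\gamma_p)\cup\tilde\gamma)-\varepsilon\bigr).
\end{equation}
Indeed, by \cite[Definition 3.2]{MS} the right side is $\frac12(\langle v,w\rangle-\langle w,v\rangle)$. It is independent of $\varepsilon$ by the reciprocity law for the Brauer group.

\section{Preparation for sums over primes}

\subsection{Boxes}
Let $y_0=\exp(\omega^{20})$. A \textit{block} is the set of primes in an interval $(y_0(1+\omega^{-10})^j,\,y_0(1+\omega^{-10})^{j+1}]$ with $j\geq0$. It is \textit{high} if its primes exceed $\exp\sqrt{\log X}$. By the prime number theorem, a block containing $p$ has $\gg p\,\omega^{-10}/\log p$ elements, and in particular at least $p^{3/4}$.

A \textit{box} is a subset of $[1,X]$ of the form
\[
\cB=\{\delta_0q_1\cdots q_k : q_i\in X_i\},
\]
where the $X_i$ are distinct blocks, $k\leq2\omega$, at least $\omega/4$ of the $X_i$ are high, all prime factors of $\delta_0$ are at most $y_0$, $\nu(\delta_0)\leq\sqrt\omega$ and $\log\delta_0\leq\omega^{30}$. We identify $\cB$ with $\prod X_i$. All estimates below are uniform in the box.

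\begin{lemma}\label{boxes}
The boxes are disjoint and cover all but $O(X\omega^{-5})$ of the positive integers up to $X$.
\end{lemma}
\begin{proof}
Disjointness is clear. The number of integers with two prime factors in one block, counted with multiplicity, is at most $X\sum_I(\sum_{p\in I,\,p\leq X}1/p)^2\ll X\omega^{-9}$, where $I$ runs over the blocks. The logarithm of the $y_0$-smooth part has average $O(\omega^{20})$, which deals with $\log\delta_0$.

For a set of primes $P$, let $\nu_P$ count the prime divisors in $P$. For $a\in\{\frac12,2\}$ we have the standard bound $\sum_{\delta\leq X}a^{\nu_P(\delta)}\ll X\exp((a-1)\sum_{p\in P,\,p\leq X}1/p)$ \cite[Chapter 0]{HT}. It deals with the three conditions on numbers of primes. If a remaining integer lies in a product set not contained in $[1,X]$, then it exceeds $X(1+\omega^{-10})^{-2\omega}$.
\end{proof}

\subsection{Frobenius elements}
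We use the following averaged Chebotarev theorem. Here $\Delta_F$ is the absolute discriminant of $F$.

\begin{theorem}[Lemke Oliver--Smith {\cite[Theorem 1.9]{LOS}}]\label{LOS}
Let $D\geq2$ and $0<\epsilon<1$. There are $c'>0$ and a set of \textit{exceptional} fields, with $O(\Delta^{2\epsilon})$ members of discriminant at most $\Delta$, having the following property. If $F\neq\Q$ is Galois over $\Q$ of degree at most $D$ and is not exceptional, then every faithful irreducible character $\chi$ of $\Gal(F/\Q)$ satisfies
\[
\Bigl|\sum_{p\leq H,\ p\nmid\Delta_F}\chi(\mathrm{Frob}_p)\Bigr|\leq H\exp(-c'\sqrt{\log H})\qquad\bigl(H\geq(\log\Delta_F)^{2+D/(2\epsilon)}\bigr).
\]
\end{theorem}

We shall sum functions that are not class functions, so we must choose Frobenius elements $\phi_p\in G_p$ with some care.

\begin{lemma}\label{frob}
The pairs $(G_p,\phi_p)$ can be chosen so that the following holds for every $D$ and all sufficiently large $X$. Let $\cB$ be a box. For all but a proportion $\exp(-\omega^{15})$ of the triples $(\delta,\delta',\delta'')\in\cB^3$, we have
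\[
|\E_{p\in X_i}f(\phi_p)|\leq\exp(-\omega^{15})
\]
whenever $X_i$ is high and $f$ is a function on $\Gal(F/\Q)$, with $|f|\leq1$, such that:
\begin{enumerate}
\item[(i)] $F/\Q$ is Galois of degree at most $D$, and is unramified outside $S_0$ and the divisors of $\delta\delta'\delta''$;
\item[(ii)] $f(hg)=\xi f(h)$ for all $h$, where $\xi\neq1$ and $g$ lies in the normal closure of the inertia group of a prime in a high block.
\end{enumerate}
\end{lemma}
\begin{proof}
Conjugate the pairs $(G_p,\phi_p)$ by independent Haar random elements of $G$. Let $f^\natural$ be the average of $f$ over conjugacy classes. There are $X^{O(1)}$ fields of degree at most $D$ with $\Delta_F\leq X^{4D}$ \cite{Sch}, and these include the fields in (i). By Hoeffding's inequality, the probability that some such field, some $f$ and some high block $I\subset[1,X]$ satisfy $|\E_{p\in I}(f-f^\natural)(\phi_p)|>D|I|^{-1/4}$ is at most $X^{O(1)}\exp(-\min_I|I|^{1/2})$. This is summable in $X$. By the Borel--Cantelli lemma, almost every choice allows us to replace $f$ by $f^\natural$.

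Apply Theorem \ref{LOS} with $\epsilon=1/(16D)$. Suppose that an exceptional field $F'$ satisfies (i) for some triple and is ramified at a high prime. Let $P$ be the product of its ramified primes exceeding $y_0$. Then $\Delta_{F'}\ll(\delta_0P)^D\leq P^{2D}$, so there are $O(Y^{1/4})$ such fields with $P\leq Y$. The probability that $P\mid\delta\delta'\delta''$ is at most $\prod_{p\mid P}3p^{-3/4}\leq P^{-1/2}$. Summing dyadically, we find that such a field exists for only a proportion $O(\exp(-\frac14\sqrt{\log X}))$ of the triples.

For any other triple, expand $f^\natural$ in irreducible characters $\chi$. By (ii), the coefficient of $\chi$ is zero if $g\in\ker\chi$. Every other $\chi$ is faithful on a subfield that is ramified at a high prime, and that subfield is not exceptional. Theorem \ref{LOS} at the two ends of the block gives $\E_{p\in X_i}\chi(\phi_p)\ll\omega^{10}\log X\cdot\exp(-\frac12c'(\log X)^{1/4})$, which suffices.
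\end{proof}

We fix such a choice from now on.

\section{Types of twists}

\subsection{A presentation of the Galois group}
Fix a finite Galois extension $E/\Q$, unramified outside $S_0$, that contains $\zeta$ and splits $\Lambda/\ell\Lambda$ for every lattice $\Lambda\subset V$. Let $E(\ell)$ be its maximal pro-$\ell$ extension, and put $\cG=\Gal(E(\ell)/\Q)$. The actions on all the $V_\delta$ factor through $\cG$, and so do all cocycles with values in their subquotients.

For $p\notin S_0$, choose $\tau_p\in I_p$ generating tame inertia, with $\kappa_p(\tau_p)=\zeta$. Let $E_1$ be the maximal elementary abelian $\ell$-extension of $E$ unramified outside $S_0$, and choose a finite set $\Sigma\subset\cG$ mapping onto $\Gal(E_1/\Q)$. Then $\Sigma$ and the $\tau_p$ generate $\cG$. Indeed, the closed subgroup that they generate maps onto $\Gal(E/\Q)$, and its intersection with $\Gal(E(\ell)/E)$ maps onto the Frattini quotient of that group.

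Let $\cF$ be the free profinite group on $\Sigma$ and the $\tau_p$, converging to $1$. Let $\cN$ be the kernel of $\cF\to\cG$. For $p\notin S_0$, lift $\phi_p$ to $\cF$, call $\tau_p,\phi_p$ the \textit{local generators} at $p$, and put
\[
\rho_p=\phi_p\tau_p\phi_p^{-1}\tau_p^{-p}\in\cN .
\]
For $p\in S_0$, the local generators are lifts to $\cF$ of a finite set of topological generators of $G_p$.

\begin{lemma}\label{relations}
There is a finite set $\cR\subset\cN$ with the following property. If a cocycle from $\cF$ to a finite $\ell$-primary $\cG$-module vanishes on $\cR$ and on all the $\rho_p$, then it factors through $\cG$.
\end{lemma}
\begin{proof}
A cocycle restricts to an equivariant homomorphism on $\cN$. If this is nonzero, its image has a simple quotient $M$, which is one of the finitely many simple $\F_\ell[\Gal(E/\Q)]$-modules. So it suffices to show that the group $U$ of equivariant homomorphisms $f:\cN\to M$ killing every $\rho_p$ is finite. We then put into $\cR$ one element outside the kernel of each nonzero $f$.

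The transgression of $f$ lies in $H^2(\cG,M)\subset H^2(G,M)$. It is locally trivial at every $p\notin S_0$, because the relation $\rho_p$ presents the tame quotient of $G_p$ and holds in the extension of $\cG$ by $M$ defined by $f$. Such classes form a finite group. So, after passing to a subgroup of finite index in $U$, each $f$ extends to a cocycle on $\cF$. This cocycle defines a class in $H^1(G_p,M)$ for each $p\notin S_0$. By Poitou--Tate duality, the map
\[
H^1(G,M)\to\bigoplus_{p\notin S_0}H^1(G_p,M)/H^1_{\rm ur}(G_p,M)
\]
has finite cokernel. So, on a smaller subgroup of finite index, we can subtract a cocycle of $\cG$ to make the extension of $f$ vanish on every $\tau_p$. It is then determined by its values on $\Sigma$.
\end{proof}

\subsection{Assignments and types}
Fix a box $\cB$. Put $S=S_0\cup\{p\mid\delta_0\}$ and $\Sigma_S=\Sigma\cup\{\tau_p:p\in S\setminus S_0\}$.

\begin{definition}
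An \textit{assignment} is a family $a=((a_\sigma)_{\sigma\in\Sigma_S},(a_i)_{1\leq i\leq k})$ of elements of $V$. For $\delta=\delta_0q_1\cdots q_k\in\cB$, let $\gamma_{a,\delta}:\cF\to V_\delta$ be the cocycle with
\[
\gamma_{a,\delta}(\sigma)=a_\sigma\ \ (\sigma\in\Sigma_S),\qquad\gamma_{a,\delta}(\tau_{q_i})=\lambda a_i,
\]
that vanishes on the other $\tau_p$. We say that $a$ is \textit{Selmer modulo $\Lambda$} for $\delta$ if $\gamma_{a,\delta}\bmod\Lambda$ factors through $\cG$, has its class in $\Sel_\delta(\Lambda)$, and restricts to $\partial a_i$ on each $G_{q_i}$.
\end{definition}

The \textit{marked elements} of $\delta$ are the elements of $\Sigma\cup\cR$, the local generators at the primes of $S$, and $\phi_{q_1},\dots,\phi_{q_k}$. This list is indexed in the same way for all $\delta\in\cB$.

\begin{definition}
The \textit{type of level $n$} of $\delta$ consists of the following data, for every marked element $g$ and every lattice $\Lambda\subset V$:
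\begin{enumerate}
\item[(T1)] the values $\kappa_{\delta_0}(g),\kappa_{q_1}(g),\dots,\kappa_{q_k}(g)$;
\item[(T2)] the untwisted action of $g$ on $\Lambda/\lambda^n\Lambda$;
\item[(T3)] the homomorphism $a\mapsto\gamma_{a,\delta}(g)\bmod\lambda^n\Lambda$ on $\Lambda$-valued assignments.
\end{enumerate}
We identify a type with the set $\cA\subset\cB$ of integers having that type.
\end{definition}

By Lemma \ref{lattice}, there are $\exp(O(\omega^2))$ types of a given level.

\begin{lemma}\label{types}
(a) Suppose that a class in $\Sel_\delta(\Lambda)$ is represented by a cocycle with values in $\Lambda^+/\Lambda$, for a lattice $\Lambda^+\supset\Lambda$. Then this cocycle comes from a Selmer assignment with $a_\sigma\in\Lambda^+$ and $a_i\in\lambda^{-1}\Lambda^+$.

(b) Let $a$ have values in $\lambda^{-n}\Lambda$. The type of level $n$ of $\delta$ determines whether $a$ is Selmer modulo $\Lambda$. It also determines whether $\gamma_{a,\delta}\equiv\partial u\pmod\Lambda$ for a given $u\in V$.
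\end{lemma}
\begin{proof}
(a) On $G_{q_i}$ the cocycle is $\partial a_i$ for some $a_i\in V$. Since $\tau_{q_i}$ acts as $\zeta$, its value at $\tau_{q_i}$ is $\lambda a_i$. At the other primes outside $S$ it is a coboundary in an unramified module, so it vanishes on $\tau_p$.

(b) We claim that $a$ is Selmer exactly when, modulo $\Lambda$, the cocycle $\gamma_{a,\delta}$ vanishes on $\cR$, agrees with $\partial a_i$ at each $\phi_{q_i}$, and agrees on the local generators at each $p\in S$ with a cocycle whose class is in $H^1_f(G_p,V_\delta)$. These conditions are necessary. They force every $\rho_p$ to be killed, so Lemma \ref{relations} applies. At the remaining primes the class is unramified, hence trivial, because Frobenius has no eigenvalue $1$ on $V_\delta$. This proves the claim, and the conditions depend only on the type. The last assertion can be checked on the generators of $\cF$, using (T1).
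\end{proof}

The modules $\Lambda/\lambda\Lambda$ are unaffected by twisting. Call $\delta\in\cB$ \textit{good} if, for every lattice $\Lambda\subset V$, each class in $H^1(G,\Lambda/\lambda\Lambda)$ that is unramified outside $S$ and trivial on all the $G_{q_i}$ is inflated from $\Gal(E/\Q)$. For good $\delta$ there are $O(1)$ such classes.

\begin{lemma}\label{good}
Goodness depends only on the type of level $1$. The proportion of elements of $\cB$ that are not good is $O(\omega^{-5})$.
\end{lemma}
\begin{proof}
A class unramified outside $S$ comes from a $\Lambda$-valued assignment with all $a_i=0$, which can be chosen independently of $\delta$. This proves the first assertion, and shows that there are $\exp(O(\sqrt\omega))$ such classes.

A class that is not inflated cuts out a nontrivial abelian $\ell$-extension $E'/E$ of bounded degree, Galois over $\Q$, with $\log\Delta_{E'}\ll\omega^{30}$. The class is nontrivial at any prime that splits completely in $E$ but not in $E'$. By the effective Chebotarev theorem \cite[Theorem 1.3]{LO}, such primes form a proportion at least $1/(2[E:\Q])$ of each high block. Here a Siegel zero of $\zeta_{E'}$ is harmless: since $[E':E]$ is odd, it would be a zero of the fixed function $\zeta_E$ \cite[Theorem 3]{Sta}. So the class is trivial at all the $q_i$ with probability at most $(1-1/(2[E:\Q]))^{\omega/4}$. Now sum over the classes.
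\end{proof}

\subsection{Chords}
We also consider assignments with values in $V^2$, that is, pairs of assignments. An assignment $a$ gives an affine action of $\cF$ on $V$ or $V^2$,
\[
g\cdot u=gu-\gamma_{a,\delta}(g).
\]
The generator $\tau_{q_i}$ acts by $u\mapsto a_i+\zeta(u-a_i)$. Looking at the generators, we see that the resulting group of affine maps depends only on $a$ and the data (T1). So the same is true of the orbit $O_i$ of $a_i$.

\begin{definition}
For $i\neq j$, a \textit{chord} of $a$ with \textit{ends} $i,j$ is a difference $u-u'$ with $u\in O_i$ and $u'\in O_j$.
\end{definition}

The set of chords with given ends is compact and stable under the twisted action of $G$. To \textit{centre $a$ at $j$} means to replace $a_\sigma$ by $a_\sigma-(\sigma-1)a_j$ and $a_i$ by $a_i-a_j$. This operation is the same for all $\delta$ of a given type. It changes $\gamma_{a,\delta}$ by $\partial a_j$, and it preserves the Selmer property and the chords.

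Suppose that $J$ contains $j$ and at least one other index, and that all chords with ends in $J$ lie in a lattice $L$. After centring at $j$, the orbits $O_i$ with $i\in J$ lie in $L$. Since $\gamma_{a,\delta}(g)=-g\cdot0$, the cocycle then has values in $L$.

\subsection{Cubes}
Let $I$ be a set of $d$ indices. Choose distinct primes $q_i^0,q_i^1\in X_i$ for $i\in I$, and one prime from each of the other blocks. We obtain a \textit{cube} of integers $\delta_x\in\cB$, indexed by $x\in\{0,1\}^I$. For a function $f$ on the cube, put $\Delta f=\sum_x(-1)^{d-|x|}f(x)$.

Let $Y_i$ be the function $\lambda x_i$, so that $Y_i^2=\lambda Y_i$, and put $Y_J=\prod_{i\in J}Y_i$. For a lattice $L$ in $V$ or $V^2$, define a module of functions on the cube by
\[
\bL=\bigoplus_{J\subset I}Y_JL .
\]
Then $\Delta\bL\subset\lambda^dL$, and every function with values in $\lambda^dL$ belongs to $\bL$. Let $G$ act on the value at $x$ through the twist by $\delta_x$. This action preserves $\bL$, because $x\mapsto\kappa_{\delta_x}(g)$ is a polynomial in the $Y_i$ over $\cO$.

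Suppose that $a_\sigma\in L$ for all $\sigma$, that $a_i\in L$ for $i\in I$, and that $\lambda a_i\in L$ for $i\notin I$. Then
\begin{equation}\label{poly}
\bigl(x\mapsto\gamma_{a,\delta_x}(g)\bigr)\in\bL\qquad\text{for every }g\in\cF .
\end{equation}
Indeed, this is a cocycle in $g$, and its value on a generator is a constant in $L$, or $Y_ia_i$, or $(\lambda-Y_i)a_i$.

\begin{lemma}\label{corner}
Let $d\geq\max(n+1,3)$. If all vertices but one of a $d$-dimensional cube have the same type of level $n$, then the last vertex has this type too.
\end{lemma}
\begin{proof}
It suffices to show that $\Delta$ kills each datum of the type. Those in (T1) and (T2) depend on at most two coordinates. For (T3), use \eqref{poly} on the whole cube if $g$ is the same at all vertices. If $g=\phi_{q_i}$ with $i\in I$, use it on the two faces $x_i=0$ and $x_i=1$, which have dimension at least $n$.
\end{proof}

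\section{Cancellation in the Cassels--Tate pairing}

This section is devoted to the following estimate.

\begin{proposition}\label{key}
Fix positive integers $n,d,C$ with $d\geq\max(n+1,6)$. Fix lattices $L'=\Lambda'\oplus\Lambda''$ and $L$ in $V^2$ such that
\[
\Lambda''\subset\Lambda'^\vee,\qquad L'\subset\lambda L,\qquad B(\lambda^{d+1}L,L)=0 .
\]
Let $X$ be sufficiently large and let $\cA\subset\cB$ be a type of level $n$. Let $z=(v,w)$ be an assignment with values in $\lambda^{-n}L'$ that is Selmer modulo $L'$ on $\cA$. Suppose that there is a set $J$, omitting at most $C$ indices, such that:
\begin{enumerate}
\item[(i)] all chords of $z$ with ends in $J$ lie in $L$;
\item[(ii)] $B(\lambda^du,u')\neq0$ for some chords $u,u'$ whose four ends are distinct and lie in $J$.
\end{enumerate}
For $\delta\in\cA$, let $\Theta(\delta)$ be the Cassels--Tate pairing of the classes of $v$ and $w$. Then
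\[
\bigl|\E_{\delta\in\cB}\,\one_\cA(\delta)\,\ee(\Theta(\delta))\bigr|\leq\exp(-\omega^3).
\]
\end{proposition}

We renumber the blocks so that $u$ has ends $1,2$, $u'$ has ends $3,4$, the indices $5,\dots,d$ lie in $J$, and $X_5$ and $X_d$ are high. We centre $z$ at $d$. Then $z_d=0$, the elements $z_1,\dots,z_{d-1}$ lie in $L$, and $\gamma_{z,\delta}$ has values in $L$ for all $\delta\in\cA$.

\subsection{Calculation of the alternating sum}
Call a cube in the directions $1,\dots,d-1$ \textit{homogeneous} if it lies in $\cA$ and all its vertices have the same type of level $n+d$.

\begin{lemma}\label{heis}
Let $Q$ be a homogeneous cube, with primes $q_i^0,q_i^1$ for $i<d$ and with $d$-th prime $b$. There is a function $\eta=\eta_Q:G\to\F_\ell$ with the following properties.
\begin{enumerate}
\item[(a)] It factors through a Galois extension of $\Q$ of bounded degree, unramified outside $S_0$ and the primes dividing the vertices of $Q$.
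\item[(b)] There is $g\in G$, lying in the normal closure of $\tau_{q_i^1}$ for every $i<d$, such that $\eta(g)\neq0$ and $\eta(hg)=\eta(h)+\eta(g)$ for all $h\in G$.
\item[(c)] Let $Q'$ be obtained from $Q$ by replacing $b$ by another prime $b'\in X_d$. If $Q'\subset\cA$, then
\[
\Delta_{Q'}\Theta-\Delta_Q\Theta=\pm\frac{\eta(\phi_{b'})-\eta(\phi_b)}{\ell},
\]
where the sign depends only on conventions.
\end{enumerate}
\end{lemma}

\begin{proof}
We give the index $0$ to objects attached to $Q$, and the index $1$ to those attached to a cube $Q'$ as in (c), if there is one. The function $\eta$ will be built from the former only.

\textbf{Step 1. The pairings.}
Let $\bL$ be the module of Section 4.4 on the $(d-1)$-dimensional cube. It has two actions of $G$, which differ by the cocycle $\beta=\kappa_{b'}/\kappa_b$. They agree on $\bL/\lambda\bL$. By \eqref{poly}, the assignment $z$ gives cocycles $\gamma^0,\gamma^1:\cF\to\bL$ for these two actions. Since $z_d=0$, they agree on the generators of $\cF$. Hence they have the same reduction
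\[
Z:\cF\to\bL/\lambda\bL .
\]

Put $\bB(f,f')=\Delta(x\mapsto B(f(x),f'(x)))$. This pairing is symmetric and equivariant for both actions. The value $\bB(Y_{J'}y,Y_{J''}y')$, for $y,y'\in L$, is $B(\lambda^{|J'|}y,\lambda^{|J''|}y')$ if $J'\cup J''=\{1,\dots,d-1\}$, and is zero otherwise. Hence $\bB(\lambda^2\bL,\bL)=0$. So we can define an $\F_\ell$-valued form on $\bL/\lambda\bL$ by
\[
\bB((\xi-1)f,f')=\xi^{(m/\ell)\{f,f'\}}\qquad(\xi\in\mu_m).
\]
The form $\{\ ,\ \}$ is $G$-invariant. It is alternating, because $\bB$ is symmetric and the adjoint of $\xi$ is $\xi^{-1}$.

Let $\bL'$ consist of the elements of $\lambda\bL$ all of whose values lie in $L'$. Since $L'\subset\lambda L$,
\begin{equation}\label{const}
\text{an $L'$-valued function that is constant modulo $\lambda^dL$ lies in $\bL'$.}
\end{equation}
For a marked element $g$, the type of level $n+d$ determines $\gamma_{z,\delta}(g)$ and $(g-1)z_i$ modulo $\lambda^dL'\subset\lambda^dL$.

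\textbf{Step 2. Local lifts.}
Call $p$ \textit{fixed} if $p\in S$ or $p=q_i$ with $i>d$, and \textit{moving} if $p$ is $q_i^0$ or $q_i^1$ with $i<d$. In both cases $\beta|_{G_p}=1$, by (T1). We construct cocycles $\gamma_p^j:G_p\to\bL$ that are local lifts at every vertex, and that satisfy $\gamma_p^j\equiv\gamma^j\pmod{\bL'}$ on the local generators.

Let $p$ be fixed. The action of $G_p$, and the restriction of $\gamma_{z,\delta}\bmod L'$ to $G_p$, are the same at all vertices of $Q$ and $Q'$. So a single local lift serves for all of them. We regard it as a cocycle $\gamma_p^0=\gamma_p^1$ with values in the constant functions $L\subset\bL$. The required congruence follows from \eqref{const} for $j=0$, and then from $\gamma^1\equiv\gamma^0\pmod{\lambda\bL}$ for $j=1$.

Let $p$ be moving, in the block $X_i$. Let $\bL_p\subset\bL$ be the submodule of functions that vanish at the vertices divisible by $p$. It is $Y_i\bL$ or $(\lambda-Y_i)\bL$, and it is unramified at $p$. Since $Y_i^2=\lambda Y_i$, we have
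\begin{equation}\label{iso}
\bB(\lambda\bL_p,\bL_p)=0 .
\end{equation}
The $\cO$-module $\bL$ is the direct sum of $\bL_p$ and the submodule of functions independent of $x_i$. Decompose
\[
\gamma^j(\phi_p)-(\phi_p-1)z_i=f^j+f'^j
\]
accordingly. The function $f'^j$ is read off from the vertices divisible by $p$. So it has values in $L'$, and $f'^0$ is constant modulo $\lambda^dL$. As before, it follows that $f'^0,f'^1\in\bL'$ and $f^1-f^0\in\lambda\bL_p$. Let $\gamma_p^j$ be the sum of $\partial z_i$ and the unramified $\bL_p$-valued cocycle that sends $\phi_p$ to $f^j$. It agrees with $\gamma^j$ at $\tau_p$, and modulo $\bL'$ at $\phi_p$.

\textbf{Step 3. Construction of $\eta$.}
By Step 2, $Z(\rho_p)=0$ if $p\notin S_0$ is fixed or moving. At all other $p\notin S_0$, including $b$, the element $\tau_p$ acts trivially on $\bL/\lambda\bL$ and $Z(\tau_p)=0$, so again $Z(\rho_p)=0$. By \eqref{const}, $Z$ vanishes on $\cR$. Lemma \ref{relations} shows that $Z$ is a cocycle of $G$. Hence so are $\gamma^0$ and $\gamma^1$ modulo $\bL'$.

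The class of $\{Z\cup Z\}$ in $H^2(G,\F_\ell)$ is everywhere locally trivial. At a fixed prime, $Z$ has values in the constant functions, which are isotropic. At a moving prime, $Z$ is cohomologous to a cocycle with values in the image of $\bL_p$, which is isotropic by \eqref{iso}. Elsewhere the class is unramified. By the Hasse principle for $H^2(G,\F_\ell)$, there is a cochain $\eta$ with $\partial\eta=\{Z\cup Z\}$, that is,
\begin{equation}\label{law}
\eta(gh)=\eta(g)+\eta(h)-\{Z(g),gZ(h)\}.
\end{equation}
Thus $Z$, $\eta$ and the action on $\bL/\lambda\bL$ define a homomorphism from $G$ to a finite group of bounded order.

If $p$ is neither fixed nor moving, then $\eta|_{I_p}$ is a homomorphism invariant under conjugation by $G_p$. So it is the restriction of an $\F_\ell$-valued Dirichlet character modulo $p$, which is trivial for almost all $p$. Subtracting these characters from $\eta$, we make it unramified at all such $p$. This gives (a).

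\textbf{Step 4. Proof of (b).}
Let $G$ act on $\bL/\lambda\bL$ by $g\cdot f=gf-Z(g)$, and note that $Y_i^2=0$ on this module. A conjugate $\sigma_i=h_i\tau_{q_i^1}h_i^{-1}$ acts by
\[
f\mapsto P_i+(1+c_iY_i)(f-P_i),\qquad P_i=h_i\cdot z_i,\quad c_i\in\F_\ell^\times .
\]
The values of $P_i$ are well defined and constant modulo $\lambda L$. As $h_i$ varies, they run over $O_i\bmod\lambda L$. Choose the $h_i$ so that the values of $P_1-P_2$ and $P_3-P_4$ are $u$ and $u'$ modulo $\lambda L$. Put
\[
g_1=[\cdots[[\sigma_1,\sigma_2],\sigma_5],\dots,\sigma_{d-1}],\qquad g_2=[\sigma_3,\sigma_4],\qquad g=[g_1,g_2].
\]
The commutator $[\sigma_1,\sigma_2]$ acts as translation by $\pm c_1c_2Y_1Y_2(P_1-P_2)$. The commutator of a translation by $f$ with $\sigma_i$ is translation by $\pm c_iY_if$. So $g_1$ and $g_2$ act by translations, and up to nonzero scalars
\[
Z(g_1)=Y_1Y_2Y_5\cdots Y_{d-1}(P_1-P_2),\qquad Z(g_2)=Y_3Y_4(P_3-P_4).
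\]
Hence $\bB(\lambda Z(g_1),Z(g_2))$ is a nonzero multiple of $B(\lambda^du,u')$. The element $g$ acts trivially and $Z(g)=0$. By \eqref{law}, we get $\eta(hg)=\eta(h)+\eta(g)$ and $\eta(g)=\pm2\{Z(g_1),Z(g_2)\}\neq0$. Finally, $g$ lies in the normal closure of each $\sigma_i$.

\textbf{Step 5. Proof of (c).}
Fix a section of $\bL\to\bL/\bL'$. Composing it with $\gamma^j\bmod\bL'$ gives cochains $\tilde\gamma^j:G\to\bL$, both of which reduce to $Z$. Put $\alpha=\tilde\gamma^1-\tilde\gamma^0$, which has values in $\lambda\bL$, and put $\beta_1=\beta^{m/\ell}$. Let $\partial_j$ and $\cup_j$ refer to the action with index $j$. We have
\[
(\partial_1\tilde\gamma^1)(g,h)=(\partial_0\tilde\gamma^0+\partial_0\alpha)(g,h)+(\beta(g)-1)\,g\tilde\gamma^1(h),
\]
where the last $g$ acts with index $0$. All terms lie in $\lambda\bL$, and $\bB(\lambda\bL,\lambda\bL)=0$. Therefore
\[
\bB(\partial_1\tilde\gamma^1\cup_1\tilde\gamma^1)-\bB(\partial_0\tilde\gamma^0\cup_0\tilde\gamma^0)
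=\partial\bB(\alpha\cup Z)+\beta_1\cup\{Z\cup Z\}.
\]
So, in the alternating sums of \eqref{CT} over $Q$ and $Q'$, we may use primitives related by $\varepsilon^1=\varepsilon^0+\bB(\alpha\cup Z)-\beta_1\cup\eta$. We obtain $\Delta_{Q'}\Theta-\Delta_Q\Theta=\sum_p\inv_pD_p$, where $D_p$ is the cocycle
\[
\bB((\tilde\gamma^1-\gamma_p^1)\cup_1\tilde\gamma^1)-\bB((\tilde\gamma^0-\gamma_p^0)\cup_0\tilde\gamma^0)-\bB(\alpha\cup Z)+\beta_1\cup\eta .
\]
Here $\gamma_p^j$ may be any family of local lifts at the vertices.

If $p$ is fixed or moving, we use the lifts of Step 2. Then $D_p=-\bB((\gamma_p^1-\gamma_p^0)\cup Z)$. This is zero for fixed $p$. For moving $p$ it is a coboundary by \eqref{iso}, since $\gamma_p^1-\gamma_p^0$ has values in $\lambda\bL_p$ and $Z-\partial z_i$ has values in the image of $\bL_p$.

At every other prime, the restrictions of $\tilde\gamma^0$, $\tilde\gamma^1$, $Z$ and $\eta$ factor through $G_p/I_p$. If also $p\neq b,b'$, then $D_p$ is inflated from $G_p/I_p$ and has invariant zero.

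Let $p=b'$. Since $z_d=0$, the values of $\tilde\gamma^1$ on $G_p$ are $L'$-valued functions. We take $\gamma_p^1=0$, and the first term of $D_p$ vanishes because $B(L',L')=0$. For the same reason $\{Z\cup Z\}=0$ on $G_p$, so $\eta|_{G_p}$ is an unramified character and $\beta_1\cup\eta$ is a cocycle. The two middle terms then form a cocycle inflated from $G_p/I_p$. Hence
\[
\inv_pD_p=\inv_p(\beta_1\cup\eta)=\pm\ord_p(b'/b)\,\eta(\phi_p)/\ell .
\]
For $p=b$ the same argument applies with the first two terms interchanged. This proves (c).
\end{proof}

\subsection{Proof of Proposition \ref{key}}
Write the elements of $\cB$ as $(y,b,o)$, where $y\in X_1\times\dots\times X_{d-1}$, $b\in X_d$, and $o$ collects the other primes. Let $\mathcal C$ denote complex conjugation. If $|f_i|\leq1$ and $f_i$ is independent of $y_i$, then $d-1$ applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{box}
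\Bigl|\E_yf(y)\prod_{i<d}f_i(y)\Bigr|^{2^{d-1}}\leq\E_{y^0,y^1}\prod_{x\in\{0,1\}^{d-1}}\mathcal C^{|x|}f(y^x),\qquad y^x=(y_i^{x_i})_i .
\end{equation}
Two independent primes from a block coincide with probability $O(\exp(-\omega^{15}))$. We discard such terms below at this cost.

Put $\Phi=\one_\cA\,\ee(\Theta)$. Then $|\E\Phi|^2\leq\E_{y,o}|\E_b\Phi|^2=\sum_{\cA'}U(\cA')$, where $\cA'\subset\cA$ runs over the types of level $n+d$ and
\[
U(\cA')=\E_{o,b,b'}\,\E_y\,\Phi(y,b',o)\,\overline{\Phi(y,b,o)}\,\one_{\cA'}(y,b,o).
\]
There are $\exp(O(\omega^2))$ terms. So it suffices to prove $|U(\cA')|^{4^{d-1}}\ll\exp(-\omega^{15})$.

Let $Q=Q(y^0,y^1)$ be the cube with vertices $(y^x,b,o)$, and let $Q'$ be the cube with vertices $(y^x,b',o)$. By H\"older's inequality, \eqref{box} and Lemma \ref{heis}(c), up to the discarded terms,
\[
|U(\cA')|^{2^{d-1}}\leq\Bigl|\E_{o,b,b',y^0,y^1}\one_{Q\subset\cA'}\,\one_{Q'\subset\cA}\ \ee\Bigl(\pm\frac{\eta_Q(\phi_{b'})-\eta_Q(\phi_b)}\ell\Bigr)\Bigr| .
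\]
The union $Q\cup Q'$ is a cube of dimension $d\geq n+1$. By Lemma \ref{corner}, the condition at the vertex $(y^1,b',o)$ follows from the conditions at the other vertices, so we drop it. Each remaining condition on $Q'$ is independent of some coordinate of $y^1$.

Now apply \eqref{box} in the variable $y^1$, with these remaining conditions as the $f_i$. They disappear. The factor $\one_{Q\subset\cA'}\,\ee(\mp\eta_Q(\phi_b)/\ell)$ does not involve $b'$. Moving the average over $b'$ inside, we get
\[
|U(\cA')|^{4^{d-1}}\ll\exp(-\omega^{15})+\E_{o,b,y^0,y^1,y^2}\bigl|\E_{b'\in X_d}f(\phi_{b'})\bigr|,
\]
where
\[
f=\ee\Bigl(\frac1\ell\sum_{x\in\{1,2\}^{d-1}}\pm\,\eta_{Q(y^0,y^x)}\Bigr).
\]
Here a term is present only if $y_i^0,y_i^1,y_i^2$ are distinct for each $i$ and all the cubes $Q(y^0,y^x)$ lie in $\cA'$.

Let $g$ be the element given by Lemma \ref{heis}(b) for $Q(y^0,y^1)$. If $x_i=2$ for some $i$, then the field attached to $Q(y^0,y^x)$ is unramified at $y_i^1$, so $g$ is trivial on it. Thus $f(hg)=\xi f(h)$ with $\xi\neq1$. Moreover, $g$ lies in the normal closure of inertia at the high prime $y_5^1$. By Lemma \ref{heis}(a), $f$ factors through a field of bounded degree ramified only at $S$ and the primes in $o,b,y^0,y^1,y^2$. Complete $y^1$ and $y^2$ to independent random elements of $\cB$. Since $X_d$ is high, Lemma \ref{frob} now gives the required bound. \qed

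\section{The Selmer coranks}

\subsection{A bound for a fixed layer}

\begin{proposition}\label{bounded}
For every box, $\E_{\delta\in\cB}\,\one_{\delta\ \mathrm{good}}\ \ell^{\rk_{c+5}(\delta)}\ll1$.
\end{proposition}
\begin{proof}
For a lattice $\Lambda\subset V$, put $\Lambda_n=\lambda^n\Lambda$. Let $H_n\subset\Sel_\delta(\Lambda_n)$ be the group of classes of $\Lambda$-valued assignments that are Selmer modulo $\Lambda_n$. We say that such an assignment \textit{spans} if its chords generate $\Lambda/\lambda\Lambda$. Let $h_n$ be the number of classes having a spanning representative. By Lemma \ref{types}, $|H_n|$ and $h_n$ depend only on the type of level $n$. They are at most $\exp(O(\omega))$.

\textbf{Step 1.} We show that
\begin{equation}\label{lower}
\ell^{\rk_{c+5}(\delta)}\ll1+\sum_\Lambda\frac{h_{5e}}{|H_{3e}|},
\end{equation}
where $\Lambda$ runs over the finitely many lattices up to scaling.

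We may assume that $\Sel_\delta(T)$ has an element of order $\ell^{c+5}$. Represent it by a Selmer assignment $v$ centred at $1$. Let $\Lambda$ be the lattice generated by $T$ and the chords of $v$, so that $v$ is $\Lambda$-valued. If $j$ is minimal with $\ell^j\Lambda\subset T$, then $j\geq c+5$. By Lemma \ref{lattice}, $T\subset\ell^{j-c}\Lambda\subset\ell^5\Lambda$. So $v$ is Selmer modulo $\Lambda_{5e}$, and it spans.

The fact that $v$ spans is witnessed by $O(1)$ of its entries modulo $\lambda\Lambda$. Indeed, $O(1)$ chords suffice, and $O(1)$ generators of $\cF$ generate its image in the affine group of $\Lambda/\lambda\Lambda$. Every Selmer assignment with the same residues in these entries spans too. Such assignments form a coset of a subgroup of bounded index, so $h_{5e}\gg|H_{5e}|$.

Identify $\Sel_\delta(\ell^j\Lambda)$ with $\Sel_\delta(\Lambda)$ by scaling. By Lemma \ref{types}(a),
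\[
\Sel_\delta(\Lambda)[\ell^{j-1}]\subset H_{ej}\subset\Sel_\delta(\Lambda)[\ell^j]\qquad(j\geq1).
\]
By Lemma \ref{lattice}, there is a map $\Sel_\delta(T)\to\Sel_\delta(\Lambda)$ whose kernel is killed by $\ell^c$. Hence
\[
|H_{5e}|/|H_{3e}|\geq|\Sel_\delta(\Lambda)[\ell^4]|/|\Sel_\delta(\Lambda)[\ell^3]|\geq\ell^{\rk_{c+5}(\delta)},
\]
which proves \eqref{lower}.

\textbf{Step 2.} Fix $\Lambda$, and let $3e\leq n<5e$. Let $P_n\subset H^1(G,\Lambda_n/\Lambda_{n+1})$ be the preimage of $\Sel_\delta(\Lambda_{n+1})$. Let $P_n'\subset H^1(G,\Lambda_{n+1}^\vee/\Lambda_n^\vee)$ be the preimage of $\Sel_\delta(\Lambda_n^\vee)$. These are the Selmer groups of an isogeny and of its dual. Their orders are $\exp(O(\omega))$ and depend only on the type of level $2$.

Put $t_n=|P_n|/|P_n'|$. By the Greenberg--Wiles formula \cite[(8.7.9)]{NSW}, $t_n$ is, up to a bounded factor, the product over $p\leq\infty$ of $|\mathrm{coker}|/|\ker|$ for the isogeny on $\Q_p$-points. This product is multiplicative under composition of isogenies, and it equals $1$ for multiplication by $\ell^2$. Therefore
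\begin{equation}\label{tam}
\prod_{3e\leq n<5e}t_n\ll1 .
\end{equation}

The map $\Sel_\delta(\Lambda_{n+1})\to\Sel_\delta(\Lambda_n)$ preserves spanning classes, and its fibres have at most $|P_n|$ elements. Its image pairs trivially with $P_n'$, since $P_n'$ dies in $\Sel_\delta(\Lambda_{n+1}^\vee)$. By orthogonality of characters,
\begin{equation}\label{lift}
h_{n+1}\leq t_n\sum_v\sum_{w\in P_n'}\ee(\langle v,w\rangle),
\end{equation}
where $v$ runs over the $h_n$ spanning classes in $H_n$.

\textbf{Step 3.} Fix a good type $\cA$ of level $n$. By Lemma \ref{types}, the classes in \eqref{lift} can be represented by the same assignments for all $\delta\in\cA$. We take $v$ spanning, $w_\sigma\in\lambda^{-1}\Lambda_n^\vee$ and $w_i\in\lambda^{-2}\Lambda_n^\vee$. We apply Proposition \ref{key} to $z=(v,w)$, with $J$ the set of all indices and
\[
L'=\Lambda_n\oplus\Lambda_n^\vee,\qquad L=\Lambda\oplus\lambda^{-2}\Lambda_n^\vee,\qquad d=n+1 .
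\]
All hypotheses except (ii) are clear. We claim that, for each $v$, condition (ii) fails for only $O(1)$ classes $w$.

Let $\bar w_i$ be the image of $w_i$ in $M=\lambda^{-2}\Lambda_n^\vee/\lambda^{-1}\Lambda_n^\vee$. It is an additive function of the class $w\in P_n'$. The second component of a chord of $z$ has image $g\bar w_i-g'\bar w_j$ in $M$. Thus the failure of (ii) is a linear condition on the $\bar w_i$, and defines a subgroup of $P_n'$.

Choose a set $J_0$ of $O(1)$ indices such that the chords of $v$ with ends in $J_0$ generate $\Lambda/\lambda\Lambda$, and choose $j_0\notin J_0$. Suppose that (ii) fails and that $\bar w_j=0$ for $j\in J_0\cup\{j_0\}$. For any other index $i$, pair the chords with ends in $J_0$ against $z_i-z_{j_0}$. The pairing of $\Lambda/\lambda\Lambda$ with $M$ induced by $\psi(\lambda^d\,\cdot\,,\cdot)$ is perfect, so $\bar w_i=0$. Hence $w$ is unramified outside $S$ and trivial on every $G_{q_i}$. Since $\cA$ is good, there are $O(1)$ such $w$. This proves the claim.

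By \eqref{lift} and Proposition \ref{key}, we obtain
\[
\E\,\one_\cA h_{n+1}\ll t_n\bigl(\E\,\one_\cA h_n+\exp(O(\omega)-\omega^3)\bigr).
\]
Put $\Omega_n=\one_{\delta\ \mathrm{good}}\,|H_{3e}|^{-1}\prod_{n\leq j<5e}t_j$. Multiply the last inequality by $\Omega_{n+1}$, which is constant on $\cA$, and sum over the $\exp(O(\omega^2))$ good types. This gives $\E\,\Omega_{n+1}h_{n+1}\ll1+\E\,\Omega_nh_n$. By \eqref{tam}, $\Omega_{3e}h_{3e}\ll1$. After $2e$ steps we get $\E\,\Omega_{5e}h_{5e}\ll1$, and \eqref{lower} finishes the proof.
\end{proof}

\subsection{The deep layers}

\begin{proposition}\label{drop}
Fix $j>2c+1$. The proportion of $\delta\in\cB$ with $\rk_j(\delta)=\rk_{3j}(\delta)\geq2$ is at most $\ell^{2c+1-j}+o(1)$.
\end{proposition}
\begin{proof}
Put $n=2ej+1$. By Lemma \ref{types}, the group $\Sel_\delta(T)[\ell^{2j}]$ is described by the same assignments for all $\delta$ in a type $\cA$ of level $n$. We need only consider types with $\rk_{2j}\geq2$. For each of them, choose assignments $v,w$ whose classes form a basis of a subgroup $(\Z/\ell^{2j})^2$.

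If $\rk_j(\delta)=\rk_{3j}(\delta)$, then $\Sel_\delta(T)$ has no cyclic summand of order in $[\ell^j,\ell^{3j})$. So $\ell^jw\in\ell^{2j}\Sel_\delta(T)$, and $\langle v,\ell^jw\rangle=0$. On $\cA$, the indicator function of our event is therefore at most
\[
\ell^{-j}\sum_{0\leq a<\ell^j}\ee(\langle v,a\ell^jw\rangle).
\]
Let $\ell^i$ be the order of the class of $w'=a\ell^jw$. There are $\ell^{2c+1}$ terms with $i\leq2c+1$. It suffices to show that Proposition \ref{key} applies to $z=(v,w')$ when $i\geq2c+2$, with its parameters taken from a finite set.

Put $L'=T^2$. For a set of indices $J$, let $L_J$ be the lattice generated by $L'$ and the chords of $z$ with ends in $J$. It lies between $L'$ and $\lambda^{-n}L'$. Start with the set of all indices, and delete two indices whenever this makes $L_J$ smaller. After $O(1)$ steps we reach a set $J$ such that $L=L_J$ is unchanged by deleting any two indices. Condition (i) holds, and there are finitely many possibilities for $L$.

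Write $V^2=V\otimes\Q_\ell^2$. Then $\End_{\Z_\ell}(T)L=T\otimes P$ for a $\Z_\ell$-lattice $P\supset\Z_\ell^2$, and Lemma \ref{lattice} gives $\ell^cT\otimes P\subset L$. After centring at an index in $J$, the cocycle of $z$ has values in $L$. So a linear form $(\alpha,\alpha')$ that is integral on $P$ gives a relation $\alpha v+\alpha'w'=0$ in $\Sel_\delta(T)$. This forces $\ell^{2j}\mid\alpha$ and $\ell^i\mid\alpha'$. By duality, $P\supset\ell^{-2j}\Z_\ell\oplus\ell^{-i}\Z_\ell$, and hence
\[
L\supset\ell^{c-2j}T\oplus\ell^{c-i}T .
\]
In particular $L'\subset\lambda L$. Let $d$ be the largest integer with $B(\lambda^dL,L)\neq0$. Then
\[
d\geq e(2j+i-2c-1)\geq2ej+e\geq\max(n+1,6).
\]

The form $B(\lambda^d\,\cdot\,,\cdot)$ on $L/\lambda L$ is nonzero, and the chords with ends in $J$ generate this space. So one of them, say $u$, is not in the kernel of the form. The chords with ends in $J$ that avoid the ends of $u$ still generate the space, and one of these pairs nontrivially with $u$. This is condition (ii).
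\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{general}]
Fix integers $R\geq2$ and $j_0\geq2c+5$. Suppose that $\rk(A_\delta)\geq2$ and $\rk_{c+5}(\delta)\leq R$. The numbers $\rk_{3^aj_0}(\delta)$, for $0\leq a\leq R$, are nonincreasing and lie in $[2,R]$. So two consecutive ones are equal. By Lemmas \ref{boxes} and \ref{good} and Propositions \ref{bounded} and \ref{drop}, the set of $\delta$ with $\rk(A_\delta)\geq2$ has upper density at most
\[
O(\ell^{-R})+2\ell^{2c+1-j_0},
\]
with an implied constant independent of $R$ and $j_0$. Hence it has density zero.

By Proposition \ref{bounded}, the sum of $\rk(A_\delta)^2$ over the good elements of the boxes is $O(X)$. By the Cauchy--Schwarz inequality, these elements contribute $o(X)$ to the sum in the theorem. There are $O(X\omega^{-5})$ other integers up to $X$. For all $\delta$ we have $\rk(A_\delta)\ll1+\nu(\delta)$, because a Selmer cocycle with values in $V_\delta$ is determined by its values on $\Sigma$ and on the $\tau_p$ with $p\mid\delta$. Since $\sum_{\delta\leq X}\nu(\delta)^2\ll X\omega^2$, the other integers contribute $O(X\omega^{-3/2})$.
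\end{proof}

For the Fermat quotients we also need the following parity theorem.

\begin{theorem}[Nekov\'a\v r \cite{Ne}]\label{parity}
Let $f$ be a cuspidal Hilbert newform of parallel weight two and trivial character over a totally real field $F$. Let $V_f$ be the self-dual twist of its Galois representation at a prime of odd residue characteristic. Then the dimension of $H^1_f(F,V_f)$ over the coefficient field is even if and only if the root number of $f$ is $1$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{fermat}]
Put $K=\Q(\zeta)$ and $F=\Q(\zeta+\zeta^{-1})$. The action of $\mu_m$ on $y$ gives $A=J_1$ a $\zeta$-multiplication. The curve $C_\delta$ is isomorphic to $y^m=\delta^{r+s}x^r(1-x)^s$, and $\ell\nmid r+s$. So $J_\delta=A_\delta$, after composing the embedding of $\Z[\zeta]$ with a suitable automorphism. Since $2\dim A=[K:\Q]$, the field $K$ is its own centralizer in $\End(A_{\overline\Q})\otimes\Q$. Its Galois invariants are $\Q$, so $A$ is primitive and Theorem \ref{general} applies.

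Over $F$, the variety $J_\delta$ has real multiplication by $F$. It corresponds to the Hilbert newform induced from its Hecke character, which has weight two, trivial character and root number $W(\delta)$ (see \cite[Sections 3 and 4.3]{Ya} for this Hecke character). The group $\Gal(K/\Q)$ acts semilinearly on the $\Q_\ell(\zeta)$-space $H^1_f(K,V_\delta)$. By Hilbert's Theorem 90,
\[
\dim_{F\otimes\Q_\ell}H^1_f(F,V_\delta)=\dim_{\Q_\ell}H^1_f(\Q,V_\delta)=\rk(J_\delta).
\]
Theorem \ref{parity} now gives $(-1)^{\rk(J_\delta)}=W(\delta)$ for every $\delta$.

It remains to show that $W(\delta)$ has average zero. By the local computation in \cite[Proposition 4.6]{Ya},
\[
W(\delta)=W_0(\delta)\prod_{p\mid\delta,\ p\neq\ell}\Bigl(\frac p\ell\Bigr),
\]
where $W_0(\delta)$ is the product of the local factors at $\ell$ and $\infty$. It depends only on the class of $\delta$ in $\Q_\ell^\times/\Q_\ell^{\times m}$. Write $\delta=un$, where $n$ is the product of the primes $p\neq\ell$ dividing $\delta$ exactly once. For fixed $u$, we have $W(un)=\pm W_0(un)(\frac n\ell)$ with a constant sign. This is a function of $n$ modulo $\ell^{N+1}$. It changes sign when $n$ is multiplied by a generator of $\mu_{\ell-1}(\Q_\ell)$, which is an $m$-th power and a quadratic nonresidue. The squarefree $n$ prime to $\ell u$ are equidistributed in the reduced classes modulo $\ell^{N+1}$, so the average is zero for each $u$. The sum of $1/u$ over all possible $u$ converges, so the total average is zero too.
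\end{proof}

\begin{example}
(a) Let $N=1$ and $r=s=1$. For every odd prime $\ell$, the Jacobian of $y^2=x^\ell+\delta^2/4$ has $\ell^\infty$-Selmer corank $0$ for half of all $\ell$-th power free $\delta$, and corank $1$ for the other half.

(b) The Jacobian of the twisted Fermat curve $X^\ell+Y^\ell=\delta$ is isogenous to the product of the $\ell-2$ varieties $J_\delta$ with $r=1$. For almost all $\delta$, its $\ell^\infty$-Selmer corank is the number of these factors with root number $-1$. The average corank is $(\ell-2)/2$.

(c) Let $f\in\Q[x]$ have degree $n\geq5$ prime to $\ell$ and Galois group $S_n$. The new part of the Jacobian of $y^m=f(x)$ has geometric endomorphism ring $\Z[\zeta]$, by a theorem of Zarhin \cite{Za}. So it is primitive, and the same holds with $m$ replaced by each $\ell^i$ for $1\leq i\leq N$. Hence the Jacobian of $\delta y^{\ell^N}=f(x)$ has Mordell--Weil rank at most $N$ over $\Q$ for almost all $\delta$.
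\end{example}

\begin{thebibliography}{99}
\bibitem{ABS} L. Alp\"oge, M. Bhargava and A. Shnidman, Integers expressible as the sum of two rational cubes, arXiv:2210.10730.
\bibitem{BK} S. Bloch and K. Kato, $L$-functions and Tamagawa numbers of motives, in \textit{The Grothendieck Festschrift I}, Birkh\"auser, 1990.
\bibitem{Ch} S. Chang, On the arithmetic of twists of superelliptic curves, arXiv:math/0509401.
\bibitem{DT} A. Diaconu and Y. Tian, Twisted Fermat curves over totally real fields, \textit{Ann. of Math.} 162 (2005).
\bibitem{Fa} G. Faltings, Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern, \textit{Invent. Math.} 73 (1983).
\bibitem{Fl} M. Flach, A generalisation of the Cassels--Tate pairing, \textit{J. Reine Angew. Math.} 412 (1990).
\bibitem{GR} B. H. Gross and D. E. Rohrlich, Some results on the Mordell--Weil group of the Jacobian of the Fermat curve, \textit{Invent. Math.} 44 (1978).
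\bibitem{HT} R. R. Hall and G. Tenenbaum, \textit{Divisors}, Cambridge Univ. Press, 1988.
\bibitem{Ko} H. Koch, \textit{Galois theory of $p$-extensions}, Springer, 2002.
\bibitem{KS1} P. Koymans and A. Smith, Sums of rational cubes and the $3$-Selmer group, arXiv:2405.09311.
\bibitem{KS2} P. Koymans and A. Smith, Tamagawa ratios and unbounded Selmer moments, arXiv:2606.31649.
\bibitem{LO} J. C. Lagarias and A. M. Odlyzko, Effective versions of the Chebotarev density theorem, in \textit{Algebraic number fields}, Academic Press, 1977.
\bibitem{LOS} R. J. Lemke Oliver and A. Smith, Faithful Artin induction and the Chebotarev density theorem, arXiv:2405.08383.
\bibitem{MS} A. Morgan and A. Smith, The Cassels--Tate pairing for finite Galois modules, arXiv:2103.08530.
\bibitem{Ne} J. Nekov\'a\v r, Compatibility of arithmetic and algebraic local constants, II: the tame abelian potentially Barsotti--Tate case, \textit{Proc. Lond. Math. Soc.} 116 (2018).
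\bibitem{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \textit{Cohomology of number fields}, 2nd ed., Springer, 2008.
\bibitem{Sch} W. M. Schmidt, Number fields of given degree and bounded discriminant, \textit{Ast\'erisque} 228 (1995).
\bibitem{SW} A. Shnidman and A. Weiss, Ranks of abelian varieties in cyclotomic twist families, arXiv:2107.06803.
\bibitem{Shu1} J. Shu, Root numbers for the Jacobian varieties of Fermat curves, \textit{J. Number Theory} 226 (2021).
\bibitem{Shu2} J. Shu, Selmer ranks in twists of CM abelian varieties, arXiv:2504.21274.
\bibitem{Sm} A. Smith, The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II, \textit{J. Amer. Math. Soc.} (2026).
\bibitem{Sta} H. M. Stark, Some effective cases of the Brauer--Siegel theorem, \textit{Invent. Math.} 23 (1974).
\bibitem{Sto} M. Stoll, On the arithmetic of the curves $y^2=x^\ell+A$, II, \textit{J. Number Theory} 93 (2002).
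\bibitem{Ya} R. Yanagihara, Root numbers for twisted Fermat quotient curves, arXiv preprint, 2025.
\bibitem{Za} Yu. G. Zarhin, Endomorphism algebras of superelliptic Jacobians, in \textit{Geometric methods in algebra and number theory}, Progr. Math. 235, Birkh\"auser, 2005.
\end{thebibliography}

\end{document}
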